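\documentclass[leqno,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Rh}{\widehat{\mathbb{R}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sig}{\operatorname{sig}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\arsinh}{\operatorname{arsinh}}
\newcommand{\arcosh}{\operatorname{arcosh}}

\title{Large deviations for the signature of random Hankel matrices\\
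and for Pad\'e poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The signature of a real symmetric matrix is the number of its positive
eigenvalues minus the number of its negative ones. For invariant ensembles,
its large deviations follow from the joint density of the eigenvalues. No such
density is known for a Hankel matrix with independent entries. We prove that
the signature of this matrix satisfies a large deviation principle with speed
$n^2$, although the matrix has only $2n-1$ free entries. The rate function is
given by elliptic integrals and is the same for a wide class of entry
densities. In particular, the matrix is positive definite with probability
$\exp\{-(7\zeta(3)/\pi^2+o(1))n^2\}$. We also obtain a large deviation
principle for the poles of the diagonal Pad\'e approximants of a random power
series.
\end{abstract}

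\noindent{\bf Keywords:} Random Hankel matrices, index, moment problem, Pad\'e
approximants, logarithmic potentials, large deviations.

\section{Introduction}

For an $n\times n$ matrix $X_n$ from the Gaussian orthogonal ensemble, the
probability of being positive definite satisfies
\begin{equation}\label{DM}
\lim_{n\to\infty}\frac1{n^2}\log\PP(X_n>0)=-\frac{\log 3}{4}\,.
\end{equation}
This formula is due to Dean and Majumdar \cite{DM}. The rate function for an
arbitrary proportion of positive eigenvalues was computed by Majumdar, Nadal,
Scardicchio and Vivo \cite{MNSV}. Both results rest on the Coulomb gas
description of the eigenvalues, whose large deviation principle (LDP) is the
theorem of Ben Arous and Guionnet \cite{BAG}.

Here we solve the same problem for the Hankel matrix
\[
H_n=(h_{i+j})_{0\le i,j<n},
\]
where $h_0,h_1,\dots$ are independent and identically distributed. This model
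was put forward by Bai \cite{Bai}. Bryc, Dembo and Jiang \cite{BDJ} proved
that its spectral distribution converges to a symmetric law, for which no
closed formula is known. To our knowledge, not even the order of
$\log\PP(H_n>0)$ had been determined.

Up to a null set, the event $H_n>0$ says that $h_0,\dots,h_{2n-2}$ are the
first moments of a positive measure on $\R$. For measures on a fixed compact
interval, the volume of the moment space was computed by Karlin and Shapley
\cite{KS}, and its uniformly distributed points are well understood
\cite{CKS,GL}. On the whole line, Dette and Nagel \cite{DN} studied laws under
which the recursion coefficients, rather than the moments, are independent. We
prove that for independent moments
\begin{equation}\label{main}
\lim_{n\to\infty}\frac1{n^2}\log\PP(H_n>0)=-\frac{7\zeta(3)}{\pi^2}
=-0.8525\ldots,
\end{equation}
and we compute the rate for every value of the signature. This behaviour is
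not shared by the other classical patterned ensemble. A symmetric Gaussian
Toeplitz matrix is positive definite with probability at least
$e^{-Cn\log n}$, since by \cite{Mec} a diagonal of size $C\sqrt{n\log n}$ is
enough.

Our proof goes through a second problem, which has its own history. The poles
of the Pad\'e approximants of a power series with random coefficients gather
near the unit circle. This was observed by Froissart \cite{Fro} and studied in
\cite{Bar,BP,DV}, among others. Those works concern typical behaviour. For the
zeros of the Taylor polynomials, an LDP is known from Zeitouni and Zelditch
\cite{ZZ}, with extensions in \cite{But,BZ}. We establish an LDP for the poles
of the diagonal approximants, whose denominators depend nonlinearly on the
coefficients. Its rate function involves an obstacle problem.

The method is to encode the sequence in a second way, as
$h_k=\sum_{j\le n}w_jz_j^k$. The signature can be read from the signs of the
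weights at the real nodes, and the Jacobian of this change of variables is
classical \cite{KS,Bar}. The difficulty lies in the integration over the
weights. They can be exponentially large while the $h_k$ stay bounded, because
of cancellations. Prescribing the signs at a set of real nodes prevents the
cancellations there. We show that, at exponential scale, the nodes then form a
logarithmic gas with two species. The unconstrained nodes carry charge one,
the constrained nodes carry charge two, and the neutralizing background
depends only on the first species. From \cite{ZZ} we borrow the idea of
replacing an $L^2$ norm by the supremum of a potential, which is a continuous
function of the measure. The passage to non-Gaussian entries is a comparison
of the kind used in \cite{BZ}.

Section \ref{s2} introduces the nodes and states the explicit results on the
signature. Section \ref{s3} describes a general random model and states two
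LDPs for it. In Section \ref{s4} we deduce the explicit results from these
LDPs, which are proved in Section \ref{s5}. The potential theory that we need
is gathered in the Appendix.

\section{Hankel matrices and quadrature nodes}\label{s2}

\subsection{Construction}\label{s21}

Let $\Pol_d$ be the space of complex polynomials of degree at most $d$. We
identify a real or complex vector $h=(h_0,\dots,h_{2n-1})$ with the linear
functional on $\Pol_{2n-1}$ that sends $x^k$ to $h_k$. By the theorem of Prony
and Sylvester, almost every $h$ has a unique representation
\begin{equation}\label{prony}
h(F)=\sum_{j=1}^n w_jF(z_j),\qquad F\in\Pol_{2n-1},
\end{equation}
with distinct \emph{nodes} $z_j\in\C$ and nonzero \emph{weights} $w_j\in\C$.
We set
\[
\mu_n=\frac1n\sum_{j=1}^n\delta_{z_j}\,.
\]
The Jacobian of the map $(w,z)\mapsto h$ is a confluent Vandermonde
determinant, equal to
\begin{equation}\label{jac}
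\pm\prod_j w_j\prod_{i<j}(z_i-z_j)^4 .
\end{equation}

When $h$ is real, the real nodes have real weights, and the other nodes come
in conjugate pairs with conjugate weights. The matrix $H_n$ represents the
quadratic form $F\mapsto h(F^2)$ on real polynomials of degree less than $n$.
Each conjugate pair contributes one positive and one negative square to this
form. Hence
\begin{equation}\label{sig}
\sig H_n=\sum_{j:\,z_j\in\R}\sgn w_j\,.
\end{equation}

The nodes have two other interpretations. First, let $\sum a_kz^k$ be a power
series, let $m\ge n-1$, and put $h_k=a_{m-n+1+k}$. The Pad\'e approximant of
type $[m/n]$ is
\[
\sum_{k\le m-n}a_kz^k+z^{m-n+1}\sum_{j=1}^n\frac{w_j}{1-z_jz}\,,
\]
so its poles are the points $1/z_j$. Second, \eqref{prony} writes the binary
form with coefficients $\binom{2n-1}{k}h_k$ as a combination of $n$ powers of
linear forms.

\subsection{Measures on the Riemann sphere}

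We work on $\Sp=\C\cup\{\infty\}$ with the chordal distance
\[
[z,w]=\frac{|z-w|}{\sqrt{1+|z|^2}\sqrt{1+|w|^2}}\le1 .
\]
The unit circle is $\T$, and $\Rh=\R\cup\{\infty\}$. A set or a measure is
\emph{symmetric} if it is invariant under complex conjugation. We write
$|\rho|$ for the mass of a positive measure $\rho$, and $\M_a(E)$ for the set
of positive measures of mass $a$ on $E$, with the weak topology. Put
\[
p_\rho(z)=\int\log[z,w]\,d\rho(w),\qquad
I(\rho,\rho')=-\int p_\rho\,d\rho',\qquad I(\rho)=I(\rho,\rho).
\]
If $|\rho|=|\rho'|$ and $p_{\rho'}$ is bounded, the logarithmic energy of the
difference is
\[
\En(\rho-\rho')=I(\rho)-2I(\rho,\rho')+I(\rho')\in[0,\infty].
\]
It is lower semicontinuous in $\rho$, strictly convex where it is finite, and
zero only for $\rho=\rho'$.

\subsection{Asymptotics of the signature}

In the whole paper, $(s_n)$ denotes a sequence of integers such that
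\begin{equation}\label{sn}
|s_n|\le n,\qquad s_n\equiv n \pmod 2,\qquad |s_n|/n\to\alpha\in[0,1].
\end{equation}

\subsubsection{The i.i.d.\ case}

We consider densities $f$ that satisfy, for some positive $c,C,\gamma$,
\begin{equation}\label{dens}
c\,\mathbf 1_{\{|x|\le c\}}\le f(x)\le Ce^{-c|x|^\gamma}.
\end{equation}
Let $\mathbf K(t)=\int_0^{\pi/2}(1-t^2\sin^2\theta)^{-1/2}d\theta$ be the
complete elliptic integral of the first kind. We define $\Phi_\T$ on $[0,1]$
by $\Phi_\T(0)=0$ and
\begin{equation}\label{param}
\alpha=\frac4{\pi^2}\int_0^k\mathbf K\big(\sqrt{1-t^2}\big)\,dt,\qquad
\Phi_\T'(\alpha)=\frac4\pi\int_0^k\mathbf K(t)\,dt,\qquad 0\le k\le1 .
\end{equation}
The first relation is an increasing bijection of $[0,1]$ onto itself.

\begin{thm}\label{iid}
Let $h_0,h_1,\dots$ be independent real random variables with a common density
satisfying \eqref{dens}. Then
\[
\lim_{n\to\infty}\frac1{n^2}\log\PP(\sig H_n=s_n)=-\Phi_\T(\alpha).
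\]
We have $\Phi_\T(1)=7\zeta(3)/\pi^2$, so that \eqref{main} holds.
Conditionally on $\sig H_n=s_n$, the measure $\mu_n$ converges in probability
to the following measure on $\T\cup\R$, where $k$ is given by \eqref{param}:
\begin{equation}\label{shape}
\frac1{\pi^2}\arccos\Big(1\wedge\frac{k}{|\sin\theta|}\Big)\,d\theta
\;+\;\frac1{\pi^2}\arsinh\Big(\frac{2k|x|}{|1-x^2|}\Big)\frac{dx}{|x|}\,.
\end{equation}
\end{thm}

For $k=1$, the measure \eqref{shape} and its energy were found by Fili and
Petsche \cite{FP} in their work on heights of totally real algebraic numbers.
At the other end, \eqref{param} gives
\[
\Phi_\T(\alpha)\sim\frac{\pi^2\alpha^2}{4\log(1/\alpha)}\qquad(\alpha\to0),
\]
a singularity of the same type as for the Gaussian ensembles \cite{MNSV}.

\begin{rem}
Adding a constant $m$ to all the entries changes $H_n$ by a matrix of rank
one, hence the signature by at most $2$. So $\sig H_n/n$ still satisfies the
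LDP with rate $\Phi_\T(|\cdot|)$ if the lower bound in \eqref{dens} holds near
some point $m$ instead of $0$. If $m\ge0$, the perturbation is nonnegative and
\eqref{main} persists. This covers entries uniform on $[0,1]$. Our method says
nothing about discrete entries, for which \eqref{main} can fail: with entries
$\pm1$, the matrix $H_n$ is never positive definite when $n\ge2$.
\end{rem}

\subsubsection{The Kostlan case}

Now let $h_0,\dots,h_{2n-2}$ be independent centered real Gaussian variables,
with $h_k$ of variance $\binom{2n-2}{k}^{-1}$. Then $H_n$ is the catalecticant
matrix of a binary form of degree $2n-2$ with the Kostlan distribution.

\begin{thm}\label{kostlan}
In this model,
\[
\lim_{n\to\infty}\frac1{n^2}\log\PP(\sig H_n=s_n)
=-\int_0^\alpha\frac{(\alpha-t)^2}{1-t^2}\,dt\,.
\]
\end{thm}

For $\alpha=1$ the integral equals $2\log2-1$. It governs the probability that
the form is a sum of even powers of real linear forms. This one value can also
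be extracted from the ellipsoids computed in \cite{BB}.

\section{Random functionals and large deviations}\label{s3}

\subsection{The random models}

We set $\beta=1$ when $h$ is real and $\beta=2$ when it is complex. For
$F\in\Pol_d$, the function $|F|_d(z)=|F(z)|(1+|z|^2)^{-d/2}$ extends
continuously to $\Sp$. We fix a compact set $K\subset\Sp$ and a probability
measure $\tau$ on $K$, both symmetric if $\beta=1$, and we make the following
assumption.

\begin{itemize}
\item[(A1)] Regularity: $K$ is non-thin at each of its points, and
$\sup_K|F|_d^2\le e^{o(d)}\int|F|_d^2\,d\tau$ uniformly in $F\in\Pol_d$.
\end{itemize}

We equip $\Pol_{2n-1}$ with the norm given by
$\|F\|^2=\int|F|_{2n-1}^2\,d\tau$, and we write $\|h\|$ for the dual norm. The
second assumption concerns the law of $h$, which may depend on $n$.

\begin{itemize}
\item[(A2)] Rough isotropy: $h/\|h\|$ has a density with respect to the
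uniform probability on the real or complex unit sphere, and the logarithm of
this density is uniformly $o(n^2)$.
\end{itemize}

We denote by $\omega$ the minimizer of $I$ on $\M_1(K)$. For $K=\T$ and
$K=\Sp$ it is the uniform probability, by rotation invariance.

\begin{lem}\label{models}
Assumptions (A1) and (A2) hold with $K=\T$ and $\tau=\omega$ for i.i.d.\ real
or complex entries whose density satisfies \eqref{dens}. They hold with
$K=\Sp$ and $\tau=\omega$ for the model of Theorem \ref{kostlan}, completed by
an independent standard Gaussian variable $h_{2n-1}$.
\end{lem}

\begin{proof}
In both cases the monomials are orthogonal, and the Cauchy--Schwarz inequality
gives (A1) with the constant $d+1$.

For $K=\T$, the dual norm is a multiple of the Euclidean norm. At a Euclidean
unit vector $u$, the density of the direction of $h$ is
\[
e^{O(n\log n)}\int_0^\infty t^{2\beta n-1}\prod_kf(tu_k)\,dt .
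\]
We may assume $\gamma\le2$, so that $\sum|u_k|^\gamma\ge1$. Then \eqref{dens}
bounds the logarithm of the integral on both sides by $O(n\log n)$.

For $K=\Sp$, we have $\|x^k\|^{-2}=2n\binom{2n-1}{k}$. The coordinates of $h$
in an orthonormal basis are thus independent centered Gaussian variables whose
variances are within a factor $2n$ of each other. The logarithm of the density
of $h/\|h\|$ is again $O(n\log n)$.
\end{proof}

\subsection{Large deviations}

We use the terminology of \cite{DZ}. Random variables $Y_n$ with values in a
compact metric space satisfy the LDP with speed $n^2$ and lower semicontinuous
rate function $\mathcal I$ if, for all closed sets $C$ and open sets $O$,
\[
\limsup\frac1{n^2}\log\PP(Y_n\in C)\le-\inf_C\mathcal I,\qquad
\liminf\frac1{n^2}\log\PP(Y_n\in O)\ge-\inf_O\mathcal I .
\]

\subsubsection{The nodes}

For a positive measure $\nu$ on $\Sp$ with $|\nu|\le1$, let
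\begin{equation}\label{sigma}
\sigma_\nu=\text{the minimizer of }\ \sigma\mapsto I(\sigma)+2I(\sigma,\nu)
\ \text{ on }\M_{2-|\nu|}(K).
\end{equation}
This is the equilibrium distribution on $K$ of a charge $2-|\nu|$ that is
repelled by $\nu$. Its potential is continuous (Lemma \ref{pot}).

\begin{thm}\label{nodes}
Under (A1) and (A2), the sequence $(\mu_n)$ satisfies the LDP in $\M_1(\Sp)$
with speed $n^2$ and rate function
\[
\mathcal I(\nu)=\frac\beta2\,\En(\nu-\sigma_\nu),
\]
except that $\mathcal I(\nu)=\infty$ if $\beta=1$ and $\nu$ is not symmetric.
The only zero of $\mathcal I$ is $\omega$.
\end{thm}

For $K=\T$ the rate function is invariant under $z\mapsto1/z$. By Section
\ref{s21}, the theorem therefore applies to the poles of the $[m_n/n]$ Pad\'e
approximants of a series with i.i.d.\ coefficients satisfying \eqref{dens},
for any $m_n\ge n-1$.

\subsubsection{The signature}

For $\alpha\in[0,1]$, set
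\begin{equation}\label{Phi}
\Phi(\alpha)=2\min\big\{\En(\mu-\omega):\ \mu\in\M_1(\Sp),\
\mu(\Rh)\ge\alpha\big\}.
\end{equation}
The constraint set is compact and convex. The minimizer $\mu^{(\alpha)}$ is
therefore unique, and it is symmetric when $K$ is.

\begin{thm}\label{signature}
Let $\beta=1$. Under (A1), (A2) and \eqref{sn},
\[
\lim_{n\to\infty}\frac1{n^2}\log\PP(\sig H_n=s_n)=-\Phi(\alpha).
\]
If moreover $\omega(\Rh)=0$, then conditionally on $\sig H_n=s_n$ the measure
$\mu_n$ converges in probability to $\mu^{(\alpha)}$.
\end{thm}

\section{Proof of Theorems \ref{iid} and \ref{kostlan}: From the variational
problem to explicit rates}\label{s4}

By Lemma \ref{models} and Theorem \ref{signature}, it remains to solve
\eqref{Phi} for the circle and for the sphere. We use the following criterion.

\begin{lem}\label{crit}
Assume $\omega(\Rh)=0$. Let $\xi\le\omega$ be a positive measure of mass
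$\alpha$, let $\hat\xi$ be its balayage onto $\Rh$, and let $u$ be its Green
potential in $\Sp\setminus\Rh$, extended by $0$ on $\Rh$. Suppose that $u$ is
continuous and equals its maximum $\kappa$ on $\supp(\omega-\xi)$. Then
$\mu^{(\alpha)}=\omega-\xi+\hat\xi$ and
\[
\Phi(\alpha)=2\int u\,d\xi,\qquad
\Phi(\alpha')\ge\Phi(\alpha)+4\kappa(\alpha'-\alpha)\quad(0\le\alpha'\le1).
\]
\end{lem}

\begin{proof}
Let $\mu=\omega-\xi+\hat\xi$. Then $p_\mu-p_\omega-u$ is constant, so
$\En(\mu-\omega)=\int u\,d\xi$. Also $\mu(\Rh)=\alpha$ and
$\int u\,d\mu=\kappa(1-\alpha)$. If $\mu'$ is a probability measure with
$\mu'(\Rh)\ge\alpha'$, then $\int u\,d\mu'\le\kappa(1-\alpha')$, and
\[
\En(\mu'-\omega)=\En(\mu-\omega)+\En(\mu'-\mu)-2\int u\,d(\mu'-\mu)
\ge\En(\mu-\omega)+2\kappa(\alpha'-\alpha).
\]
Taking $\alpha'=\alpha$ identifies the minimizer, and the rest follows.
\end{proof}

In both cases below, $\kappa$ is a continuous function of $\alpha$. The lemma
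then gives $\Phi'=4\kappa$, and clearly $\Phi(0)=0$.

\begin{proof}[Proof of Theorem \ref{iid}]
Fix $k=\sin a$ with $0<a\le\pi/2$. Parametrize the upper half of the unit disc
by $z=e^{i\zeta}$, where $\zeta=\theta+it$, $0<\theta<\pi$ and $t>0$. On this
half-strip, $k/\sin\zeta$ has positive real part and avoids $[k,\infty)$.
Hence the principal branch of
\[
g(\zeta)=\frac1\pi\arcsin\frac{k}{\sin\zeta}
\]
is holomorphic there. It decays exponentially as $t\to\infty$ and has
logarithmic singularities at the two corners. So
\[
u(e^{i\zeta})=\int_t^\infty\operatorname{Re}g(\theta+it')\,dt'
\]
is harmonic and continuous up to the boundary, with
$\partial_tu=-\operatorname{Re}g$ and $\partial_\theta u=-\operatorname{Im}g$.
It is invariant under $\theta\mapsto\pi-\theta$. On the vertical sides $g$ is
purely imaginary, so $u=0$ there. The boundary values of $g$ give
\begin{align*}
-\partial_tu&=\tfrac1\pi\arcsin(1\wedge k/\sin\theta)&&(t=0),\\
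\partial_\theta u&=\tfrac1\pi\arcosh(1\vee k/\sin\theta)
&&(t=0,\ \theta\le\pi/2),\\
\partial_\theta u&=\tfrac1\pi\arsinh(k/\sinh t)&&(\theta=0).
\end{align*}

Extend $u$ to $\Sp$ by $u(\bar z)=u(1/\bar z)=u(z)$. By the first line, $u$ is
the Green potential of the measure
\[
\xi=\frac1{\pi^2}\arcsin\Big(1\wedge\frac k{|\sin\theta|}\Big)\,d\theta
\ \le\ \frac{d\theta}{2\pi}=\omega
\]
on $\T$. The first term of \eqref{shape} is $\omega-\xi$. By the third line,
the second term is $\hat\xi$. By the second line and the maximum principle,
$u$ attains its maximum
\[
\kappa=\frac1\pi\int_0^a\arcosh\frac k{\sin\theta}\,d\theta
\]
on the arcs $|\sin\theta|\ge k$, which carry $\omega-\xi$. So Lemma \ref{crit}
applies with $\alpha=|\xi|$, and $\alpha$ increases from $0$ to $1$ with $k$.
Differentiating in $k$, we find
\begin{align*}
\frac{d\alpha}{dk}&=\frac4{\pi^2}\int_a^{\pi/2}
\frac{d\theta}{\sqrt{\sin^2\theta-k^2}}
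=\frac4{\pi^2}\,\mathbf K\big(\sqrt{1-k^2}\big),\\
\frac{d\kappa}{dk}&=\frac1\pi\int_0^a\frac{d\theta}{\sqrt{k^2-\sin^2\theta}}
=\frac1\pi\,\mathbf K(k).
\end{align*}
Thus $\Phi=\Phi_\T$.

For $k=1$ we have $\xi=\omega$. The Green function of the upper half-plane at
$(e^{i\theta},e^{i\theta'})$ is
$2\sum_{m\ge1}m^{-1}\sin m\theta\,\sin m\theta'$. Therefore
\[
\Phi(1)=4\sum_{m\ge1}\frac2m
\Big(\int_0^\pi\sin m\theta\,\frac{d\theta}{2\pi}\Big)^2
=\frac8{\pi^2}\sum_{m\text{ odd}}\frac1{m^3}=\frac{7\zeta(3)}{\pi^2}\,.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{kostlan}]
View $\Sp$ as the unit sphere with equator $\Rh$, and let $t\in[-1,1]$ be the
height. Under $\omega$ the height is uniform. Let $\xi$ be the restriction of
$\omega$ to $\{|t|\le\alpha\}$. The longitude and
$y=\operatorname{artanh}t$ are conformal coordinates, and $u$ depends only on
$|y|$. For $t>0$, the derivative $du/dy$ equals the mass of $\xi$ above height
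$t$, which is $(\alpha-t)_+/2$. So Lemma \ref{crit} applies, and
\[
\Phi'(\alpha)=4\kappa=2\int_0^\alpha\frac{\alpha-t}{1-t^2}\,dt .
\]
Integration in $\alpha$ gives the result.
\end{proof}

\section{Proof of Theorems \ref{nodes} and \ref{signature}: A gas with two
charges}\label{s5}

The nodes and the signs of the weights depend only on $h/\|h\|$. By (A2), we
may and do assume that $h$ is uniformly distributed in the unit ball. All
error terms below are uniform in the points and polynomials involved. We write
$A\approx B$ when $\log(A/B)=o(n^2)$.

We use the functions
\begin{equation}\label{V}
M(\rho)=\sup_Kp_\rho,\qquad
V_\nu(z)=\sup\big\{p_\sigma(z)-M(\sigma+\nu):\ \sigma\in\M_{2-|\nu|}(\Sp)\big\}.
\end{equation}
Their properties are listed in the next lemma, which is proved in the
Appendix.

\begin{lem}\label{pot}
The function $M$ is finite and continuous on $\{|\rho|\le2\}$. For
$|\nu|\le1$ the following hold.
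\begin{itemize}
\item[(a)] There is a constant $c_\nu$ such that
$V_\nu=p_{\sigma_\nu}+c_\nu$. Moreover $V_\nu+p_\nu\le0$ on $K$.
\item[(b)] The functions $V_\nu(z)$ and $p_{\sigma_\nu}(z)$ are finite and
jointly continuous in $(\nu,z)$, and $\nu\mapsto\sigma_\nu$ is continuous.
\item[(c)] We have $\sigma_\nu\le2\omega$. If $\nu\le2\omega$, then
$\sigma_\nu=2\omega-\nu$. If $\sigma_\nu=\nu$, then $\nu=\omega$.
\end{itemize}
\end{lem}

\subsection{Polynomials with prescribed zeros}

For $z\in\C$, let $e_z$ be the functional
$e_z(F)=F(z)(1+|z|^2)^{-(2n-1)/2}$ on $\Pol_{2n-1}$. For a set
$Z=\{z_1,\dots,z_r\}\subset\C$ with $r\le n$, put
\[
\nu_Z=\frac1n\sum_i\delta_{z_i},\qquad Q_Z(x)=\prod_i(x-z_i),\qquad
\Delta_Z=\prod_{i<l}[z_i,z_l],
\]
and
\[
b_Z(z)=e^{nV_{\nu_Z}(z)}\prod_i[z,z_i].
\]
Let $\Pol(Z)$ be the subspace of polynomials in $\Pol_{2n-1}$ that vanish on
$Z$. Let $G_Z$ be the Gram matrix of $e_{z_1},\dots,e_{z_r}$, and let $D_n$ be
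the Gram determinant of $1,x,\dots,x^{2n-1}$.

\begin{lem}\label{poly}
Write $\nu=\nu_Z$ and $a=2-|\nu|$.
\begin{itemize}
\item[(i)] For $F\in\Pol(Z)$ and $z\in\C$, we have
$|e_z(F)|\le e^{o(n)}b_Z(z)\|F\|$.
\item[(ii)] For every $z\in\C$ there is an $F\in\Pol(Z)$ with $\|F\|=1$ and
$|e_z(F)|\ge e^{-o(n)}b_Z(z)$. If $\beta=1$, $Z$ is symmetric and
$z\in[-n,n]$, then we can also require that $F/Q_Z\ge0$ on $\R$.
\item[(iii)]
$D_n\det G_Z\approx\Delta_Z^2\exp\{n^2(I(\sigma_\nu)-2ac_\nu)\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $d=2n-1-r$. Every $F\in\Pol(Z)$ can be written as
\[
F=R\,Q_Z\prod_i(1+|z_i|^2)^{-1/2},\qquad R\in\Pol_d,
\]
and then $|e_z(F)|=|R|_d(z)\prod_i[z,z_i]$. We define $\|R\|_Z=\|F\|$. For
$R\neq0$, let $n\sigma$ be the counting measure of the $d$ zeros of $R$ in
$\Sp$, where a deficit in the degree counts as zeros at $\infty$. Then
$|R|_d$ is a constant multiple of $e^{np_\sigma}$, and (A1) gives
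\begin{equation}\label{ratio}
\frac{|R|_d(z)}{\|R\|_Z}=\exp\big\{n\,p_\sigma(z)-nM(\sigma+\nu)+o(n)\big\}.
\end{equation}

(i) Add to $\sigma$ a mass $1/n$ at the antipode of $z$. The new measure has
mass $a$ and the same potential at $z$. By uniform continuity of $M$, the
value $M(\sigma+\nu)$ changes by $o(1)$. So \eqref{ratio} is at most
$e^{nV_\nu(z)+o(n)}$, which is (i). Since $V_\nu+p_\nu\le0$ on $K$, we also
have $\|R\|_Z\le\sup_\Sp|R|_d\,e^{-nV_\nu}$. Altogether,
\begin{equation}\label{equiv}
\|R\|_Z=e^{o(n)}\sup_\Sp|R|_d\,e^{-nV_\nu}.
\end{equation}

(ii) By compactness, it is enough to treat sequences along which
$\nu\to\nu_*$ and $z\to z_*\in\Sp$. Choose rotations $g_n$ of the sphere that
tend to the identity and satisfy $g_nz_*=z$. Let $y_1,y_2,\dots$ be
independent points with law proportional to $\sigma_{\nu_*}$, and let $R$ have
the zeros $g_ny_1,\dots,g_ny_d$. By the law of large numbers, almost surely
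$\sigma\to\sigma_{\nu_*}$ and $p_\sigma(z)\to p_{\sigma_{\nu_*}}(z_*)$. By
Lemma \ref{pot}(a), $M(\sigma_{\nu_*}+\nu_*)\le-c_{\nu_*}$. So \eqref{ratio}
is at least $e^{nV_{\nu_*}(z_*)-o(n)}$, and we conclude by Lemma \ref{pot}(b).

In the symmetric case, take instead the zeros $g_ny_l$ and
$\overline{g_ny_l}$ for $l\le d/2$, together with $\infty$ if $d$ is odd. Then
$R$ can be chosen nonnegative on $\R$. The two limits are unchanged, because
$\sigma_{\nu_*}$ is symmetric, $[z,\bar y]=[z,y]$ for real $z$, and
$[z,\infty]\ge1/(2n)$.

(iii) Let $D_Z$ be the Gram determinant of $1,\dots,x^d$ for $\|\cdot\|_Z$.
The basis $1,\dots,x^{r-1}$, $Q_Z,\dots,x^dQ_Z$ of $\Pol_{2n-1}$ is
unitriangular with respect to the monomials. Hence
\[
D_n=D'\,D_Z\prod_i(1+|z_i|^2)^{d+1},
\]
where $D'$ is the Gram determinant of $1,\dots,x^{r-1}$ in the quotient
$\Pol_{2n-1}/\Pol(Z)$. The $e_{z_i}$ form a basis of the dual of this
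quotient, so $\det G_Z=|\det(e_{z_i}(x^{l-1}))_{i,l\le r}|^2/D'$. The
Vandermonde formula now gives the identity
\[
D_n\det G_Z=\Delta_Z^2D_Z .
\]

To estimate $D_Z$, let $y_0,\dots,y_d\in\Sp$ maximize
\[
T=\prod_{i<l}[y_i,y_l]\prod_ie^{-nV_\nu(y_i)} .
\]
Consider the map from $\Pol_d$ to $\C^{d+1}$ that evaluates a polynomial at
these points, with the weights $(1+|y_i|^2)^{-d/2}e^{-nV_\nu(y_i)}$ and the
obvious convention at $\infty$. Its determinant has modulus $T$. By
maximality, the corresponding Lagrange polynomials have weighted supremum norm
$1$. So the image of the unit ball of that norm lies between the $\ell^1$ ball
and the $\ell^\infty$ ball. Comparing volumes and using \eqref{equiv}, we get
$D_Z\approx T^2$. Finally, by the weighted Fekete theorem (P2) of the Appendix
and by compactness,
\[
\frac1{n^2}\log T^2
=-\min_{\sigma\in\M_a(\Sp)}\Big(I(\sigma)+2\int V_\nu\,d\sigma\Big)+o(1).
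\]
The expression in brackets equals
$\En(\sigma-\sigma_\nu)-I(\sigma_\nu)+2ac_\nu$, and (iii) follows.
\end{proof}

\subsection{The density of the nodes}

Let $\mathcal X$ be the compact set of pairs $(\nu,\lambda)$ of positive
measures with $|\nu|+|\lambda|=1$ that satisfy the following condition. If
$\beta=1$, then $\nu$ is symmetric and $\lambda$ is carried by $\Rh$. If
$\beta=2$, then $\lambda=0$. On $\mathcal X$ we define
\begin{align*}
\Gamma(\nu,\lambda)&=I(\sigma_\nu)-2I(\nu+2\lambda,\sigma_\nu),\\
J(\nu,\lambda)&=\frac\beta2\big(I(\nu+2\lambda)+\Gamma(\nu,\lambda)\big)
=\frac\beta2\,\En(\nu+2\lambda-\sigma_\nu).
\end{align*}
Note that $\nu+2\lambda$ and $\sigma_\nu$ have the same mass. By Lemma
\ref{pot}(b), $\Gamma$ is continuous, so $J$ is lower semicontinuous.

Densities of nodes are taken with respect to a product reference measure. If
$\beta=2$, each node contributes the factor $(1+|z|^2)^{-2}d^2z$. If
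$\beta=1$, each conjugate pair contributes this factor, and each real node
contributes $(1+x^2)^{-1}dx$. The total mass is at most $C^n$. Factors that
come from labelling the nodes are $e^{O(n\log n)}$ and play no role.

A \emph{splitting} is a partition of the $n$ nodes into sets
$Z=\{z_1,\dots,z_r\}$ and $X=\{x_1,\dots,x_s\}\subset\R$, with $X$ empty if
$\beta=2$. We call it \emph{admissible} if $X\subset[-n,n]$ and $Q_Z$ has
constant sign on $X$. Let $\varrho(Z,X)$ be the density of the nodes at
$Z\cup X$, on the event that the weights at all the points of $X$ are
positive. Put
\[
\Pi(Z,X)=\Delta_Z\,\Delta_X^4\prod_{i,j}[z_i,x_j]^2 .
\]

\begin{prop}\label{density}
For every splitting,
\[
\varrho(Z,X)\ge\Pi(Z,X)^\beta
\exp\Big\{-\frac\beta2n^2\,\Gamma(\nu_Z,\nu_X)-o(n^2)\Big\}.
\]
For every admissible splitting,
\[
\varrho(Z,X)\le\frac{\Pi(Z,X)^\beta}{\prod_i\min_j[z_i,x_j]}
\exp\Big\{-\frac\beta2n^2\,\Gamma(\nu_Z,\nu_X)+o(n^2)\Big\},
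\]
where the denominator is $1$ if $X$ is empty.
\end{prop}

\begin{proof}
Write $h=\sum_iu_ie_{z_i}+\sum_jv_je_{x_j}$. Let $\B$ be the set of $(u,v)$
such that $\|h\|\le1$ and all $v_j\ge0$, with $h$ real if $\beta=1$. It is a
convex body of real dimension $\beta n$. In the coordinates $h_k$, the unit
ball has volume $\approx D_n^{\beta/2}$. We express \eqref{jac} in terms of
$(u,v)$. The powers of $1+|z|^2$ combine into chordal distances and the
reference measure, and we obtain
\[
\varrho(Z,X)\approx D_n^{-\beta/2}\Delta_{Z\cup X}^{4\beta}
\int_\B\prod_i|u_i|^\beta\prod_jv_j\;du\,dv .
\]

Let $\bar u_i$ and $\bar v_j$ be the maxima of $|u_i|$ and $v_j$ on $\B$. We
use the Remez inequality of \cite{BG} in degree one: in a convex body of
dimension $N$, a linear form has modulus at most $\varepsilon$ times its
maximal modulus on a fraction at most $4N\varepsilon$ of the volume. So, on at
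least half of $\B$, each of the $n$ weights exceeds $1/(16n^2)$ times its
maximum in modulus. Hence
\begin{equation}\label{rho}
\varrho(Z,X)\approx D_n^{-\beta/2}\Delta_{Z\cup X}^{4\beta}\,\vol(\B)
\prod_i\bar u_i^{\,\beta}\prod_j\bar v_j\,.
\end{equation}

\emph{The volume.} Let $\B_0$ be the section $\{v=0\}$ of $\B$. It is an
ellipsoid of volume $\approx(\det G_Z)^{-\beta/2}$. Let $\mathcal N(v)$ be the
distance from $\sum v_je_{x_j}$ to the span of the $e_{z_i}$. Equivalently,
$\mathcal N(v)$ is the norm of the restriction of $\sum v_je_{x_j}$ to
$\Pol(Z)$. The projection of $\B$ to the variables $v$ is
\[
\B_1=\{v\ge0:\ \mathcal N(v)\le1\},
\]
and the fibre above $v$ is a translate of $(1-\mathcal N(v)^2)^{1/2}\B_0$.
Therefore $\vol(\B)\approx\vol(\B_0)\vol(\B_1)$.

\emph{The constrained weights.} By Lemma \ref{poly}(i),
$\mathcal N(v)\le e^{o(n)}\sum_jv_jb_Z(x_j)$. So $\B_1$ contains the simplex
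with a vertex at $0$ and edges of lengths $e^{-o(n)}/b_Z(x_j)$ along the axes.

If the splitting is admissible, let $F$ be given by Lemma \ref{poly}(ii) at
$x_j$, with $F/Q_Z\ge0$. All the terms of $h(F)=\sum_lv_le_{x_l}(F)$ have the
same sign, and $|h(F)|\le1$ on $\B$. Thus
\begin{equation}\label{vbar}
\bar v_j\le e^{o(n)}/b_Z(x_j).
\end{equation}
Up to a factor $e^{o(n^2)}$, the quantity $\vol(\B_1)\prod_j\bar v_j$ is
therefore at least $\prod_jb_Z(x_j)^{-2}$ for every splitting, and equal to it
for admissible ones.

\emph{The free weights.} Let $Z_i=Z\setminus\{z_i\}$, and let $F_i$ be the
element of $\Pol(Z_i)$ of least norm with $e_{z_i}(F_i)=1$. By Lemma
\ref{pot}(b), $V_{\nu_{Z_i}}=V_{\nu_Z}+o(1)$. So Lemma \ref{poly}(i) and (ii)
give
\[
\|F_i\|=\frac{e^{o(n)}}{b_{Z_i}(z_i)}\,,\qquad
\prod_i\|F_i\|\approx\Delta_Z^{-2}\prod_ie^{-nV_{\nu_Z}(z_i)} .
\]
By duality, $\|F_i\|$ is the maximum of $|u_i|$ over the complex functionals
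$\sum_lu_le_{z_l}$ of norm at most $1$. Separating real and imaginary parts if
$\beta=1$, we get $\bar u_i\ge\|F_i\|/2$.

For the reverse bound, note that $u_i=h(F_i)-\sum_jv_je_{x_j}(F_i)$. By Lemma
\ref{poly}(i),
\[
|e_{x_j}(F_i)|\le e^{o(n)}\|F_i\|\,\frac{b_Z(x_j)}{[z_i,x_j]}\,.
\]
For an admissible splitting, \eqref{vbar} then yields
$\bar u_i\le e^{o(n)}\|F_i\|/\min_j[z_i,x_j]$.

\emph{Conclusion.} Insert these estimates and Lemma \ref{poly}(iii) into
\eqref{rho}, recalling that $X$ is empty if $\beta=2$. The determinant $D_n$
cancels. Apart from the minima, the distances contribute the $\beta$-th power
of
\[
\Delta_{Z\cup X}^4\cdot\Delta_Z^{-1}\cdot\Delta_Z^{-2}\cdot
\prod_{i,j}[z_i,x_j]^{-2}=\Pi(Z,X).
\]
With $\nu=\nu_Z$, $\lambda=\nu_X$ and $a=2-|\nu|$, the remaining factor is the
exponential of $-\beta n^2$ times
\[
\tfrac12I(\sigma_\nu)-ac_\nu+\int V_\nu\,d(\nu+2\lambda).
\]
This equals $\frac12\Gamma(\nu,\lambda)$, because
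$V_\nu=p_{\sigma_\nu}+c_\nu$ and $|\nu+2\lambda|=a$.
\end{proof}

\subsection{Upper and lower bounds}

\begin{prop}\label{bounds}
\begin{itemize}
\item[(i)] Let $C\subset\mathcal X$ be closed. Let $A_n$ be the event that the
nodes have an admissible splitting with positive weights on $X$ and with
$(\nu_Z,\nu_X)\in C$. Then
\[
\limsup\frac1{n^2}\log\PP(A_n)\le-\inf_CJ .
\]
\item[(ii)] Let $(\nu,\lambda)\in\mathcal X$, and let $O$ be a neighbourhood
of $\nu+\lambda$. If $\beta=1$ and $s_n\ge0$ satisfies \eqref{sn} with
$\alpha=|\lambda|$, then
\[
\liminf\frac1{n^2}\log\PP(\mu_n\in O,\ \sig H_n=s_n)\ge-J(\nu,\lambda).
\]
If $\beta=2$, the same bound holds without the condition on the signature.
\end{itemize}
\end{prop}

\begin{proof}
(i) For $0<\eta<1$, let $I_\eta$ be the energy for the continuous kernel
$-\log([z,w]\vee\eta)$. In the fraction that appears in the upper bound of
Proposition \ref{density}, every distance has a nonnegative exponent. We
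replace each distance by its maximum with $\eta$, and then restore the minima
and the diagonal terms. This bounds the fraction by
\[
\eta^{-5n}\exp\Big\{-\frac\beta2n^2I_\eta(\nu_Z+2\nu_X)\Big\}.
\]
There are at most $2^n$ splittings, and the reference measure has mass
$e^{O(n)}$. The upper limit is therefore at most
\[
-\frac\beta2\inf_{(\nu,\lambda)\in C}
\big(I_\eta(\nu+2\lambda)+\Gamma(\nu,\lambda)\big).
\]
As $\eta\downarrow0$, the continuous functions in brackets increase to
$2J/\beta$. Since $C$ is compact, their infima converge as well.

(ii) We may assume $J(\nu,\lambda)<\infty$, so that $\nu$ and $\lambda$ have
finite energy. Smooth $\nu$ with the heat kernel of the sphere, and average
$\lambda$ over small rotations of the circle $\Rh$. The quadratic form $I$ is
nonnegative and diagonal in spherical harmonics, so both regularizations
converge in energy. Since $\Gamma$ is continuous, we may assume that
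$\nu=|\nu|\bar\nu$ and $\lambda=|\lambda|\bar\lambda$, where $\bar\nu$ and
$\bar\lambda$ are probabilities with bounded densities on $\Sp$ and $\Rh$.
When a mass is zero we take the uniform probability.

If $\beta=2$, draw the $n$ points of $Z$ independently from $\bar\nu$. If
$\beta=1$, draw the $s_n$ points of $X$ independently from $\bar\lambda$, and
form $Z$ from $(n-s_n)/2$ independent points of law $\bar\nu$ and their
conjugates. In the latter case $Z$ has no real point, so by \eqref{sig}
positive weights on $X$ imply $\sig H_n=s_n$.

The law of this sample has density at most $e^{O(n)}$ with respect to the
reference measure. The logarithms of all the distances in $\Pi$, including
those between conjugate points, are square integrable. By the law of large
numbers, in probability,
\[
(\nu_Z,\nu_X)\to(\nu,\lambda),\qquad
\frac1{n^2}\log\Pi(Z,X)\to-\frac12I(\nu+2\lambda).
\]
So there is a set of configurations of reference measure at least $e^{-O(n)}$
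on which $\mu_n\in O$ and, by Proposition \ref{density},
$\varrho\ge\exp\{-n^2J(\nu,\lambda)-o(n^2)\}$. We integrate over this set.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{nodes}]
The splitting with $X$ empty is admissible, and $J(\nu,0)=\mathcal I(\nu)$.
Proposition \ref{bounds}(i) gives the upper bound. Part (ii) gives the lower
bound, with $s_n\in\{0,1\}$ if $\beta=1$. The zero of $\mathcal I$ is
identified by Lemma \ref{pot}(c).
\end{proof}

For the signature, the obstacle problem disappears once we minimize.

\begin{lem}\label{var}
Let $\beta=1$. The minimum of $J$ over
$\{(\nu,\lambda)\in\mathcal X:|\lambda|=\alpha\}$ is $\Phi(\alpha)$. If
$\omega(\Rh)=0$, then every minimizer satisfies $\nu+\lambda=\mu^{(\alpha)}$.
\end{lem}

\begin{proof}
Given such a pair, set
\[
\mu=\lambda+\tfrac12\nu+\tfrac12(2\omega-\sigma_\nu).
\]
By Lemma \ref{pot}(c), this is a sum of three positive measures. It has mass
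$1$ and satisfies $\mu(\Rh)\ge\alpha$. Since
$\nu+2\lambda-\sigma_\nu=2(\mu-\omega)$, we get
\begin{equation}\label{Jmu}
J(\nu,\lambda)=2\En(\mu-\omega)\ge\Phi(\alpha).
\end{equation}

Conversely, write $\mu^{(\alpha)}=\nu_*+\lambda_*$ with
$\lambda_*\in\M_\alpha(\Rh)$ and $\nu_*\ge0$. We claim that $\nu_*\le\omega$.
This is clear if $\alpha=1$. Otherwise, $\nu_*$ minimizes
$I(\nu)+2\int(p_\omega-p_{\lambda_*})\,d\nu$ on $\M_{1-\alpha}(\Sp)$. By (P1)
of the Appendix, there is a constant $c$ such that
$p_{\mu^{(\alpha)}}+c\le p_\omega$ quasi-everywhere, hence everywhere, with
equality on $\supp\nu_*$. By (P5), $\mu^{(\alpha)}\le\omega$ on this support,
which proves the claim. Now Lemma \ref{pot}(c) gives
$\sigma_{\nu_*}=2\omega-\nu_*$. For the pair $(\nu_*,\lambda_*)$ we thus have
$\mu=\mu^{(\alpha)}$, and equality holds in \eqref{Jmu}.

Finally, suppose that $\omega(\Rh)=0$, and let $(\nu,\lambda)$ be any
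minimizer. Then $\mu=\mu^{(\alpha)}$, whose restriction to $\Rh$ is
$\lambda_*$. So $\lambda\le\lambda_*$, and these measures coincide because
their masses do. It follows that $\nu\le2\nu_*\le2\omega$. Hence
$\sigma_\nu=2\omega-\nu$ and $\mu=\nu+\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{signature}]
Since $-h$ has the same law as $h$, we may assume $s_n\ge0$. The lower bound
follows from Proposition \ref{bounds}(ii) and Lemma \ref{var}.

For the upper bound, fix $\varepsilon>0$. If $\nu$ gives mass at least
$\varepsilon$ to a closed neighbourhood of $\infty$ of chordal diameter
$\delta$, then $I(\nu)\ge\varepsilon^2\log(1/\delta)$. The function $\Gamma$
is bounded and $\delta$ is arbitrary. So, by Theorem \ref{nodes}, the event
$B_n$ that more than $\varepsilon n$ nodes have modulus larger than $n$
satisfies $n^{-2}\log\PP(B_n)\to-\infty$.

Suppose that $\sig H_n=s_n$ and that $B_n$ does not occur, and let
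$s=(s_n-\lceil\varepsilon n\rceil)_+$. Go through the nodes in $[-n,n]$ in
increasing order, and form the partial sums of the signs of their weights. By
\eqref{sig}, these sums reach $s$. For $1\le j\le s$, let $x_j$ be the node at
which they first reach $j$. The weight at $x_j$ is positive. The signs at the
nodes strictly between $x_j$ and $x_{j+1}$ add up to zero, so there is an even
number of such nodes.

Let $X=\{x_1,\dots,x_s\}$, and let $Z$ be the set of all the other nodes. Then
$Q_Z$ has constant sign on $X$, and the splitting is admissible. We apply
Proposition \ref{bounds}(i) and let $\varepsilon\to0$, using the compactness
of $\mathcal X$ and the lower semicontinuity of $J$. For every closed
$C\subset\M_1(\Sp)$, we obtain
\[
\limsup\frac1{n^2}\log\PP(\mu_n\in C,\ \sig H_n=s_n)
\le-\inf\{J(\nu,\lambda):\ \nu+\lambda\in C,\ |\lambda|=\alpha\}.
\]
By Lemma \ref{var}, the right side is $-\Phi(\alpha)$ for $C=\M_1(\Sp)$. It is
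strictly smaller when $\omega(\Rh)=0$ and $\mu^{(\alpha)}\notin C$. This
proves both assertions.
\end{proof}

\section{Appendix: Equilibrium in the field of a measure}

\subsection{Classical facts}

The following results are in \cite[Chapters I--IV]{ST}. See \cite{GZ} for
potential theory on the sphere, and \cite{Fug} for (P5). As usual, ``q.e.''
means outside a polar set.

\begin{itemize}
\item[(P1)] (Frostman.) Let $E$ be compact and $a>0$. Let $q$ be lower
semicontinuous on $E$ and finite on a non-polar set. Then
$I(\sigma)+2\int q\,d\sigma$ has a unique minimizer on $\M_a(E)$. Among
measures of finite energy, it is characterized by the existence of a constant
$c$ such that $p_\sigma+c\le q$ q.e.\ on $E$ and $p_\sigma+c\ge q$ on
$\supp\sigma$.
\item[(P2)] (Fekete.) If continuous functions $q_n$ converge uniformly to $q$
on $\Sp$, and $m/n\to a>0$, then
\[
\frac2{n^2}\log\max_{y\in\Sp^m}\prod_{i<l}[y_i,y_l]\prod_ie^{-nq_n(y_i)}
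\longrightarrow-\min_{\sigma\in\M_a(\Sp)}\Big(I(\sigma)+2\int q\,d\sigma\Big).
\]
\item[(P3)] (Lower envelope.) If $\rho_n\to\rho$, then
$\limsup p_{\rho_n}=p_\rho$ q.e.
\item[(P4)] (Domination.) Let $|\rho|=|\sigma|>0$ and $I(\sigma)<\infty$. If
$p_\rho\le p_\sigma+c$ on $\supp\sigma$, then this inequality holds
everywhere.
\item[(P5)] (de la Vall\'ee Poussin.) Let $|\rho|=|\rho'|$, with $p_{\rho'}$
bounded. If $p_\rho+c\le p_{\rho'}$ everywhere, then $\rho\le\rho'$ on the set
where equality holds.
\end{itemize}

Potentials are finely continuous, and $K$ is non-thin at each of its points.
Consequently, a bound $p_\rho\le c$ that holds q.e.\ on $K$ holds everywhere
on $K$.

\subsection{Proof of Lemma \ref{pot}}

The function $M$ is finite because $K$ is not polar. It is upper
semicontinuous because $p_\rho(z)$ is jointly upper semicontinuous. If
$\rho_n\to\rho$, then (P3) and non-thinness give
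$\limsup M(\rho_n)\ge M(\rho)$ along every subsequence. So $M$ is continuous,
as was observed in \cite{ZZ}.

(a) Apply (P1) on $K$ with $q=-p_\nu$, and use non-thinness. We obtain a
constant $c_\nu$ such that
\begin{equation}\label{frost}
p_{\sigma_\nu}+p_\nu+c_\nu\le0\ \text{ on }K,\qquad
\text{with equality on }\supp\sigma_\nu .
\end{equation}
Taking $\sigma=\sigma_\nu$ in \eqref{V} shows that
$V_\nu\ge p_{\sigma_\nu}+c_\nu$. For any $\sigma$ of the same mass, we have
\[
p_\sigma-M(\sigma+\nu)\le-p_\nu=p_{\sigma_\nu}+c_\nu
\quad\text{on }\supp\sigma_\nu ,
\]
and (P4) gives the reverse inequality.

(b) The function $V_\nu$ is bounded above because $M$ is bounded below. It is
nonnegative, as one sees by placing $\sigma$ at the antipode of $z$. Joint
upper semicontinuity follows from \eqref{V} by compactness.

Now let $(\nu_n,z_n)\to(\nu,z)$, and choose rotations $g_n$ that tend to the
identity and satisfy $g_nz=z_n$. In the definition of $V_{\nu_n}(z_n)$, take
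for $\sigma$ the image of $\sigma_\nu$ under $g_n$, rescaled to have mass
$2-|\nu_n|$. Since $M$ is continuous, we get
$\liminf V_{\nu_n}(z_n)\ge V_\nu(z)$. So $V_\nu(z)$ is jointly continuous.

The mean of $\log[\,\cdot\,,w]$ over the sphere is $-1/2$ for every $w$. Hence
$c_\nu$ is the mean of $V_\nu$ plus $(2-|\nu|)/2$, and it depends continuously
on $\nu$. This gives the joint continuity of $p_{\sigma_\nu}(z)$. Taking
Laplacians gives the continuity of $\sigma_\nu$.

(c) For $\nu=0$ we have $\sigma_0=2\omega$ and $V_0=2p_\omega+c_0\le0$ on $K$.
By \eqref{V} and \eqref{frost},
\[
p_{\sigma_\nu+\nu}+c_\nu\le V_0\quad\text{on }\Sp .
\]
On $\supp\sigma_\nu$ the left side vanishes, so equality holds there. By (P5),
$\sigma_\nu+\nu\le2\omega$ on that set, whence $\sigma_\nu\le2\omega$.

If $\nu\le2\omega$, then $2\omega-\nu$ is a positive measure of finite energy
carried by $\supp\omega$, and it satisfies \eqref{frost} with the constant
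$c_0$. By (P1), it equals $\sigma_\nu$. Finally, if $\sigma_\nu=\nu$, then
$\nu\in\M_1(K)$, and \eqref{frost} is the characterization of $\omega$ given
by (P1). \hfill$\Box$

\begin{thebibliography}{MNSV09}\small

\bibitem[Bai99]{Bai} Z.~D. Bai. Methodologies in spectral analysis of large
dimensional random matrices, a review. \emph{Statist. Sinica} 9, 1999.

\bibitem[Bar05]{Bar} P.~Barone. On the distribution of poles of Pad\'e
approximants to the $Z$-transform of complex Gaussian white noise.
\emph{J. Approx. Theory} 132, 2005.

\bibitem[BB05]{BB} A.~Barvinok and G.~Blekherman. Convex geometry of orbits.
In \emph{Combinatorial and Computational Geometry}, MSRI Publ. 52, 2005.

\bibitem[BAG97]{BAG} G.~Ben Arous and A.~Guionnet. Large deviations for
Wigner's law and Voiculescu's non-commutative entropy. \emph{Probab. Theory
Related Fields} 108, 1997.

\bibitem[BP09]{BP} D.~Bessis and L.~Perotti. Universal analytic properties of
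noise: introducing the $J$-matrix formalism. \emph{J. Phys. A} 42, 2009.

\bibitem[BG73]{BG} Yu.~A. Brudnyi and M.~I. Ganzburg. On an extremal problem
for polynomials in $n$ variables. \emph{Math. USSR Izv.} 7, 1973.

\bibitem[BDJ06]{BDJ} W.~Bryc, A.~Dembo and T.~Jiang. Spectral measure of large
random Hankel, Markov and Toeplitz matrices. \emph{Ann. Probab.} 34, 2006.

\bibitem[But16]{But} R.~Butez. Large deviations for the empirical measure of
random polynomials: revisit of the Zeitouni--Zelditch theorem.
\emph{Electron. J. Probab.} 21, 2016.

\bibitem[BZ17]{BZ} R.~Butez and O.~Zeitouni. Universal large deviations for
Kac polynomials. \emph{Electron. Commun. Probab.} 22, 2017.

\bibitem[CKS93]{CKS} F.-C. Chang, J.~H.~B. Kemperman and W.~J. Studden. A
normal limit theorem for moment sequences. \emph{Ann. Probab.} 21, 1993.

\bibitem[DM06]{DM} D.~S. Dean and S.~N. Majumdar. Large deviations of extreme
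eigenvalues of random matrices. \emph{Phys. Rev. Lett.} 97, 2006.

\bibitem[DZ98]{DZ} A.~Dembo and O.~Zeitouni. \emph{Large Deviations Techniques
and Applications}. Springer, second edition, 1998.

\bibitem[DN12]{DN} H.~Dette and J.~Nagel. Distributions on unbounded moment
spaces and random moment sequences. \emph{Ann. Probab.} 40, 2012.

\bibitem[DV24]{DV} S.~Dostoglou and P.~Valettas. On the clustering of Pad\'e
zeros and poles of random power series. Preprint, 2024.

\bibitem[FP15]{FP} P.~Fili and C.~Petsche. Energy integrals over local fields
and global height bounds. \emph{Int. Math. Res. Not.}, 2015.

\bibitem[Fro69]{Fro} M.~Froissart. Approximation de Pad\'e: application \`a la
physique des particules \'el\'ementaires. \emph{RCP 25}, vol.~9, CNRS,
Strasbourg, 1969.

\bibitem[Fug92]{Fug} B.~Fuglede. Some properties of the Riesz charge
associated with a $\delta$-subharmonic function. \emph{Potential Anal.} 1,
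1992.

\bibitem[GL04]{GL} F.~Gamboa and L.-V. Lozada-Chang. Large deviations for
random power moment problem. \emph{Ann. Probab.} 32, 2004.

\bibitem[GZ17]{GZ} V.~Guedj and A.~Zeriahi. \emph{Degenerate Complex
Monge--Amp\`ere Equations}. European Mathematical Society, 2017.

\bibitem[KS53]{KS} S.~Karlin and L.~S. Shapley. Geometry of moment spaces.
\emph{Mem. Amer. Math. Soc.} 12, 1953.

\bibitem[MNSV09]{MNSV} S.~N. Majumdar, C.~Nadal, A.~Scardicchio and P.~Vivo.
Index distribution of Gaussian random matrices. \emph{Phys. Rev. Lett.} 103,
2009.

\bibitem[Mec07]{Mec} M.~W. Meckes. On the spectral norm of a random Toeplitz
matrix. \emph{Electron. Commun. Probab.} 12, 2007.

\bibitem[ST97]{ST} E.~B. Saff and V.~Totik. \emph{Logarithmic Potentials with
External Fields}. Springer, 1997.

\bibitem[ZZ10]{ZZ} O.~Zeitouni and S.~Zelditch. Large deviations of empirical
measures of zeros of random polynomials. \emph{Int. Math. Res. Not.}, 2010.

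\end{thebibliography}
\end{document}
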